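\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{subsection}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\theoremstyle{definition}
\newtheorem{constr}[subsection]{Construction}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\bb}{\mathfrak b}

\title{Existence of log canonical flips for 4-folds in char $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that flips exist for log canonical pairs of dimension $4$ over an algebraically closed field of characteristic $p>3$. Resolution of singularities in dimension $4$ is not assumed. In every dimension and every positive characteristic, we prove that the flip of a log canonical pair exists if, away from the flipping locus, the pair is klt and has a log resolution.
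\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field $k$ is algebraically closed of characteristic (char) $p>0$. Boundaries have rational coefficients, except in Remark \ref{r-real}.

In char $0$, klt flips exist in all dimensions [\ref{BCHM}]. Log canonical (lc) flips are harder. They were constructed by Fujino [\ref{Fujino}] in dimension $4$, and by Birkar [\ref{B-lc}] and Hacon--Xu [\ref{HX-lc}] in general. These proofs use resolution of singularities and vanishing theorems.

In char $p>5$, Birkar [\ref{B}, Theorem 1.1] constructed flips for $\Q$-factorial dlt $3$-folds, building on Hacon--Xu [\ref{HX}]. This was extended to lc $3$-folds by Waldron [\ref{W}] and Hashizume--Nakamura--Tanaka [\ref{HNT}], and to $p=5$ by Hacon--Witaszek [\ref{HW5}]. For $4$-folds, Hacon--Witaszek [\ref{HW4}] ran the LMMP in two relative situations, and Waldron [\ref{W4}] proved a cone theorem for effective pairs. Both works assume $p>5$ and the existence of log resolutions.\\

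{\textbf{\sffamily{Log canonical flips.}}} Here is the main result.

\begin{thm}\label{t-main}
Let $(X,B)$ be an lc pair of dimension $4$ over $k$ of char $p>3$. Let $X\to Z$ be a projective birational contraction such that $-(K_X+B)$ is ample$/Z$. Then the log canonical algebra $\mathcal R(K_X+B/Z)$ is finitely generated. In particular, if $X\to Z$ is small, then its flip exists.
\end{thm}

We do not assume that $X$ is $\Q$-factorial, that the contraction is extremal, or that $(X,B)$ has a log resolution. The proof is completed in Section \ref{s-lc}.\\

{\textbf{\sffamily{Flips in any dimension.}}} When all the lc centres lie in the exceptional locus, neither the dimension nor the characteristic matters.

\begin{thm}\label{t-any}
Let $(X,B)$ be an lc pair over $k$ of char $p>0$, and $f\colon X\to Z$ a projective birational contraction such that $-(K_X+B)$ is ample$/Z$. Let $U\subset X$ be the complement of the exceptional locus. Assume that $(U,B|_U)$ is klt, and that it has a log resolution or $\dim X\le 4$. Then $\mathcal R(K_X+B/Z)$ is finitely generated.
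\end{thm}

This is proved in Section \ref{s-any}.\\

{\textbf{\sffamily{Finite generation.}}} Both theorems rest on the next criterion, which is proved in Sections \ref{s-filt}--\ref{s-sa}. For a divisorial valuation $v$ and a pluricanonical form $s$, we write $v(s)$ for the logarithmic order of $s$ (see \ref{ss-forms}).

\begin{thm}\label{t-fg}
Let $Y\to Z=\Spec R$ be a proper birational morphism of normal varieties over $k$. Let $\Delta$ be a boundary on $Y$, with $K_Y+\Delta$ not necessarily $\Q$-Cartier. Put $S=\bigoplus_{m\ge0} S_m$ where $S_m=H^0(Y,\lfloor m(K_Y+\Delta)\rfloor)$. Assume that for each nonzero $g\in R$ there is $\epsilon>0$ such that
$$
v(s)\ge \epsilon\, m\, v(g)
$$
for all $m$, all $s\in S_m$, and all divisorial valuations $v$ over $Z$. Then $S$ is finitely generated.
\end{thm}

{\textbf{\sffamily{What remains open.}}} One expects lc flips to exist in all dimensions and characteristics, and we do not prove this. In dimension $d$, our argument needs a log resolution away from the exceptional locus, together with log resolutions and Theorem \ref{t-3} in dimension $<d$. The assumption $p>3$ enters only through Theorem \ref{t-3}. We do not treat contractions of extremal rays or termination for $4$-folds.\\

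{\textbf{\sffamily{About the proofs.}}} To prove Theorem \ref{t-fg} we take sums of forms of different degrees which vanish to a fixed order at a point, and study their leading terms with the Cartier operator. This gives a Zariski decomposition, and then a property of its positive part which forces semi-ampleness.

Several ingredients come from earlier work. Combining a saturation property with Diophantine approximation is an idea of Shokurov [\ref{Shokurov}]. Measuring log discrepancies of real valuations by Frobenius, or by logarithmic forms, is due to Canton [\ref{Canton}] and Temkin [\ref{Temkin}] respectively. Lemma \ref{l-val} adapts Berkovich's construction of multiplicative seminorms [\ref{Berkovich}]. Section \ref{s-sa} uses test ideals as in Musta\c{t}\u{a} [\ref{Mustata}], and relies on Keel [\ref{Keel}]. The passage to lc pairs follows the plan of [\ref{B-lc}] and [\ref{HX-lc}]: lower the reduced boundary, use special termination, and glue by Koll\'ar's method.

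\section{Preliminaries}

\subsection{Pairs} We use the terminology of [\ref{B}]. Thus $a(E,X,B)$ is the log discrepancy, and the lc and klt conditions refer to all prime divisors $E$ on normal birational models. An \emph{lc place} is an $E$ with $a(E,X,B)=0$. Divisors on different birational models are compared after pullback to a common model.

Finite generation can be checked after extending $k$ to a larger algebraically closed field. Inequalities between log discrepancies and orders of vanishing survive such an extension, since a divisor violating them could be spread out and specialized. So we may assume that $k$ is uncountable.

\subsection{Valuations and forms}\label{ss-forms}
Let $Z$ be a variety of dimension $d$. A \emph{divisorial valuation} over $Z$ is $v=\alpha\ord_E$, where $\alpha\in\Q^{>0}$ and $E$ is a prime divisor over $Z$. Extensions of $v$ to finite field extensions, and its nontrivial restrictions to subfields containing $k$, are again divisorial.

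Let $\K_m$ be the space of rational $m$-canonical forms, so $\K_0=k(Z)$, and let $\K=\bigoplus_{m\in\mathbb Z}\K_m$. For $s\in\K_m$ put $v(s)=\alpha(\ord_E s+m)$. A \emph{log form} is a nonzero form $d\log f_1\wedge\dots\wedge d\log f_d$. Every log form $\eta$ satisfies $v(\eta)\ge0$, and for each $v$ equality holds for some $\eta$. If $(X,B)$ is a pair birational to $Z$ on which $v$ has a centre, then
\begin{equation}\label{e-disc}
v(s)=m\,a(v,X,B)+v(\Div s+mB).
\end{equation}

We use Izumi's theorem in the following form, which combines [\ref{Rees}] and [\ref{Swanson}]. If $Z=\Spec R$ is normal and $\mathfrak p$ is the centre of a divisorial valuation $v$, then there is a constant $A$ such that
\begin{equation}\label{e-izumi}
\{g\in R\mid v(g)\ge An\}\subset\mathfrak p^n\quad\text{for all } n.
\end{equation}

\subsection{The Cartier operator}\label{ss-cartier}
We always write $q=p^e$ with $e\ge1$. The iterated Cartier operator $C^e\colon\K_1\to\K_1$ fixes log forms. It extends to maps $C^e\colon \K_{q(n-1)+1}\to\K_n$ by the rule $C^e(s^q\eta)=sC^e(\eta)$. A computation in local coordinates gives
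\begin{equation}\label{e-cartier}
v(C^es)\ge v(s)/q
\end{equation}
for divisorial $v$. Suppose that $\omega$ generates the canonical sheaf of a smooth affine variety, and that $g\neq0$ is a regular function. By strong $F$-regularity, $C^e(gg'\omega)=\omega$ for some $e$ and some regular $g'$.

\subsection{Models defined by valuations}\label{ss-proj}
Let $Z$ be normal and affine. Let $\mathcal E$ consist of the prime divisors on $Z$ and finitely many exceptional ones. Take rational numbers $a_E\in[0,1]$ for $E\in\mathcal E$, almost all equal to $1$. Let $S_m$ be the set of forms in $\K_m$ with logarithmic order $\ge ma_E$ along each $E\in\mathcal E$.

Suppose that $S=\bigoplus S_m$ is finitely generated. Then $\Proj S$ is normal and birational over $Z$, its prime divisors belong to $\mathcal E$, and the divisor $K+\sum(1-a_E)E$ on it is ample and corresponds to $\OO(1)$. Indeed, let $E$ be a prime divisor on $\Proj S$. For large divisible $m$, some section of $\OO(m)(E)$ has a pole along $E$ and satisfies the conditions imposed by all the members of $\mathcal E$ other than $E$. It is not in $S_m$. So $E\in\mathcal E$, and the condition along $E$ is sharp.

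\subsection{Adjunction}\label{ss-adj}
Let $(X,B)$ be lc and let $F$ be the normalization of a component of $\lfloor B\rfloor$. Write $K_F+B_F=(K_X+B)|_F$. If the coefficients of $B$ lie in a DCC set, then those of $B_F$ lie in a DCC set depending only on the first [\ref{B}, Proposition 4.2].

The pair $(F,B_F)$ is lc. More generally, let $I$ be an ideal which is nonzero on $F$. An inequality $a(v,X,B)\ge\epsilon v(I)$ for all $v$ implies the same inequality on $F$, and this also holds after localizing at a point of $X$. No resolution of $X$ is needed: a divisor over $F$ gives a point of codimension $2$ on some model of $X$, where the question is one about surfaces (cf. [\ref{Kollar}, Section 4.1]).

\subsection{Semi-ampleness}\label{ss-sa}
We use the following results.

$\bullet$ A nef line bundle $L$ on a projective $k$-scheme is semi-ample if it is so on $\mathbb E(L)$, the reduced closed union of the subvarieties on which $L$ is not big [\ref{Keel}, 1.9]. In particular, nilpotents can be ignored.

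$\bullet$ For a projective morphism of varieties over our uncountable field $k$, a line bundle is relatively semi-ample if it is semi-ample on all closed fibres [\ref{CT}, Theorems 1.1 and 1.2].

$\bullet$ Semi-ampleness descends along proper surjections onto normal varieties.

Now let $V$ be reduced and projective over an affine variety, and let $L$ be a line bundle on $V$. Put $\LL_V=\Spec_V\bigoplus_{n\ge0}L^n$. Assume that $L$ is semi-ample on the normalization $V^\nu$. Then
$$
g\colon \LL_{V^\nu}\to \hat V:=\Spec\textstyle\bigoplus_{n\ge0} H^0(V^\nu,L^n)
$$
is proper and surjective with connected fibres. The image $\mathcal R_0$ of $\LL_{V^\nu}\times_{\LL_V}\LL_{V^\nu}$ in $\hat V\times\hat V$ is proper, hence finite, over both factors. We call the equivalence relation on $\hat V(k)$ generated by $\mathcal R_0$ the \emph{gluing relation}.

\begin{lem}\label{l-glue}
If the classes of the gluing relation have bounded size, then $L$ is semi-ample.
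\end{lem}
\begin{proof}
The relation is a finite composite of copies of $\mathcal R_0$, so it is a finite set-theoretic equivalence relation. In char $p$ it has a geometric quotient [\ref{Kollar-q}, Theorem 6]. The quotient map is finite, so the quotient is affine by Chevalley's theorem. Hence $\OO(\hat V)$ is finite over the graded subring of functions which are constant on classes. The homogeneous elements of positive degree of this subring therefore have no common zero on $V^\nu$. They take equal values at points with the same image in $V$, so suitable $p$-powers of them descend to $V$.
\end{proof}

\subsection{Results in dimension at most $3$}\label{ss-3}
Log resolutions exist for excellent schemes of dimension $\le3$ [\ref{CP}][\ref{CJS}]. For quasi-projective varieties they can be chosen projective.

\begin{thm}\label{t-3}
Let $(F,B)$ be an lc pair of dimension $\le3$ over $k$ of char $p>3$. Then it has a $\Q$-factorial dlt model. Let $F\to Z$ be a projective morphism to a quasi-projective variety, with image of positive dimension, such that $K_F+B$ is $\Q$-linearly equivalent$/Z$ to an effective divisor. Then some LMMP$/Z$ on the dlt model terminates, and on its output the log divisor is semi-ample$/Z$.
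\end{thm}

The dlt models and the LMMP come from [\ref{B}][\ref{HNT}] when $p>5$, and extend to $p=5$ by [\ref{HW5}]; see also [\ref{BWX}, Theorem 2.18]. Xu [\ref{Xu}] proves for $p>3$ that a nef lc divisor of Kodaira dimension $\ge1$ on a projective $3$-fold is semi-ample. For surfaces see [\ref{Tanaka}].

The relative form of semi-ampleness follows as usual. Compactify a log resolution over a projective closure $\overline Z$, pass to a log minimal model over $\overline Z$, and add the pullback of a sufficiently ample divisor. The pair can be kept lc [\ref{Tanaka-2}]. Its log divisor becomes nef by the cone theorem, and it has Kodaira dimension $\ge1$.

\subsection{Extracting an lc place}\label{ss-extract}
Let $P$ be an exceptional lc place of an lc pair $(F,B)$ of dimension $\le3$, with $p>3$. On a log resolution, take the birational transform of $B$ plus the reduced exceptional divisor minus $\frac12P$, and apply Theorem \ref{t-3} over $F$. It follows that $\bigoplus_m\{g\in\OO_F\mid \ord_Pg\ge m\}$ is finitely generated. By \ref{ss-proj}, its $\Proj$ has $P$ as its only exceptional divisor. We call this model, with its crepant boundary, the \emph{extraction} of $P$. It commutes with restriction to open subsets of $F$. If $P$ lies on $F$, the extraction is $F$ itself.

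\section{Filtrations and the Cartier operator}\label{s-filt}

\subsection{Setting}\label{ss-setting}
In Sections \ref{s-filt}--\ref{s-sa}, $S$ is as in Theorem \ref{t-fg} and $d=\dim Z$. Fix a separating transcendence basis $x_1,\dots,x_d\in R$, and put $\omega=dx_1\wedge\dots\wedge dx_d$. Choose $g_0\in R\setminus\{0\}$ so that, where $g_0\ne0$, the map $Y\to Z$ is an isomorphism, $\Delta=0$, and the $x_i$ are \'etale coordinates. After replacing $g_0$ by a power, we have
$$
g_0\omega\in S_1\qquad\text{and}\qquad g_0^mS_m\subset R\,\omega^m .
$$
Put $c=g_0^2\omega$, so that $S[1/c]=R[1/g_0][\omega^{\pm1}]$. We use the hypothesis of Theorem \ref{t-fg} only for $g_0$, and we denote its constant by $\epsilon$.

Fix $r>0$ with $r\Delta$ integral. Then
\begin{equation}\label{e-sat}
C^e(S_{q(n-1)+1})\subset S_n\quad\text{whenever } r\mid n .
\end{equation}
Indeed, let $E$ be a prime divisor on $Y$ with coefficient $1-a_E$ in $\Delta$. By (\ref{e-cartier}), the logarithmic order of $C^es$ along $E$ is at least $(n-1+\frac1q)a_E>na_E-1$. Both this order and $na_E$ are integers.

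Let $a\ge0$. An \emph{$a$-filtration} is a function $\phi$ from the homogeneous elements of $S$ to $[0,\infty]$, with $\phi(0)=\infty$, such that
$$
\phi(s+s')\ge\min\{\phi(s),\phi(s')\},\quad \phi(ss')\ge\phi(s)+\phi(s'),\quad \phi(C^es)\ge\frac{\phi(s)}q-a .
$$
The first condition is for $s,s'$ of the same degree, and the last is for the degrees in (\ref{e-sat}). Put $\hat\phi(s)=\lim_j\phi(s^j)/j$.

\begin{lem}\label{l-val}
Let $\phi$ be an $a$-filtration, and let $s\in cS$ be homogeneous with $\hat\phi(s)<\infty$. Then there is a real valuation $w$ on the homogeneous elements of $\K$ such that $w\ge\phi$ on $S$, $w(s)=\hat\phi(s)$, and
\begin{equation}\label{e-w}
w(C^e\eta)\ge\frac{w(\eta)-w(c)}q-a\quad\text{for all }\eta\in\K_1\text{ and all } e.
\end{equation}
\end{lem}
\begin{proof}
Call a function $\psi\ge0$ \emph{admissible} if it satisfies the first two conditions above, $\psi(h^j)=j\psi(h)$ for $j\ge1$, and
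$$
\psi(C^e(ch))\ge\psi(h)/q-a\qquad\text{for } h\in S_{q(n-1)},\ r\mid n. \leqno(*)
$$
The function $\hat\phi$ is admissible. To check $(*)$, note that for each $q'=p^{e'}$ the form $c'=g_0^{2q'}(x_1\cdots x_d)^{q'-1}\omega\in S_1$ satisfies $C^{e'}c'=c$. Hence $C^e(ch)=C^{e+e'}(c'h^{q'})$, and we let $e'\to\infty$.

An admissible $\psi$ with $\psi(s)<\infty$ is finite on every $h\ne0$. Indeed, by \ref{ss-cartier} there is a homogeneous $h'\in S[1/c]$ with $C^e(chh')=1$. Multiplying by $c^{qn}$, with $n$ large and divisible by $r$, gives
$$
\psi(h)\le q(n\psi(c)+a)\le q(n\psi(s)+a).
$$

Say that $g$ is \emph{multiplicative} for $\psi$ if $\ps i(gh)=\psi(g)+\psi(h)$ for all $h$. For $g\ne0$, consider the increasing limit
$$
\psi_g(h)=\lim_j\big(\psi(hg^j)-j\psi(g)\big).
$$
It is admissible, because $C^e(chg^{qj})=g^jC^e(ch)$ and we may take $j$ divisible by $r$. The element $g$ is multiplicative for $\psi_g$, and so is every element multiplicative for $\psi$. The values of all these elements are unchanged.

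Consider the admissible $\psi\ge\hat\phi$ for which $s$ is multiplicative and $\psi(s)=\hat\phi(s)$. This set contains $\hat\phi_s$ and is closed under suprema of chains. A maximal element $w$ satisfies $w=w_g$ for all $g$. So it is a valuation, and it extends to $\K$. Finally, (\ref{e-w}) follows from $(*)$ after multiplying $\eta/c$ by a suitable $q$-th power.
\end{proof}

The hypothesis of Theorem \ref{t-fg} concerns only divisorial valuations. The next lemma transfers it to $w$ without using a resolution.

\begin{lem}\label{l-div}
Let $w$ be a real valuation on the homogeneous elements of $\K$ which is nonnegative on $S$ and satisfies (\ref{e-w}). Then $\epsilon\, w(g_0)\le w(s)/m+a$ for all nonzero $s\in S_m$ with $m>0$.
\end{lem}
\begin{proof}
We may assume that $w(g_0)>0$. Fix a rational number $\rho>0$, and put $\kappa=\rho/(2dp^2)$.

\emph{Step 1.} We construct an almost orthogonal $p$-basis. By (\ref{e-w}), the Cartier operator is continuous for $w$. Every $\K_0^p$-subspace of $\K_0$ is an intersection of kernels of maps $g\mapsto C(g\eta)$, so it is closed. Starting with $L_0=\K_0^p$, we can therefore choose $f_i\notin L_{i-1}$ and $L_i=L_{i-1}(f_i)$, for $1\le i\le d$, such that
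$$
w(f_i-g)\le w(f_i)+\kappa\quad\text{for all } g\in L_{i-1}.
$$

The same inequality holds if $g$ is algebraic of degree $<p$ over the completion of $L_{i-1}$. Indeed, $f_i$ is purely inseparable, so all the conjugates of $g$ have the same distance from $f_i$, and their mean lies in the completion. Thus $w(f_i-g)\le\min\{w(f_i),w(g)\}+\kappa$ for such $g$. Factoring polynomials of degree $<p$ gives
$$
w\Big(\sum_{j<p}g_jf_i^j\Big)\le\min_j w(g_jf_i^j)+p\kappa\quad\text{for } g_j\in L_{i-1}.
$$

Apply this along the tower $L_0\subset\dots\subset L_d=\K_0$, and then along its Frobenius powers. In the expansion $g=\sum_{0\le\alpha_i<q}g_\alpha^qf^\alpha$ of any $g\in\K_0$, we get
\begin{equation}\label{e-orth}
w(g_\alpha^qf^\alpha)\ge w(g)-dp\kappa(1+p+\dots+p^{e-1})\ge w(g)-dp\kappa q .
\end{equation}

\emph{Step 2.} Let $\iota\colon\K_0\to\K_0[[u_1,\dots,u_d]]$ be the Taylor homomorphism with $\iota(f_i)=f_i(1+u_i)$. Modulo $(u_1^q,\dots,u_d^q)$ we have $\iota(g)=\sum g_\alpha^qf^\alpha(1+u)^\alpha$. Given $\beta\ne0$, choose $q$ with $|\beta|<q\le p|\beta|$. By (\ref{e-orth}), the coefficient of $u^\beta$ in $\iota(g)$ has value at least $w(g)-\rho|\beta|/2$.

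Let $w^\rho$ be the Gauss valuation giving each $u_i$ the value $\rho$. We have shown that, for each $g\ne0$, the series $\iota(g)$ converges for $w^\rho$, and its constant term has strictly smaller value than every other term. We express this by saying that $g$ is \emph{good} for $w$.

\emph{Step 3.} For a given $g$, goodness follows from finitely many strict inequalities on the valuation. To see this, let $P(f,T)\in k[f][T]$ be a minimal equation of $g$ over $k(f)$. It is separable. Let $g_n\in\K_0[u]$ be the truncation of $\iota(g)$ in degree $n$, and write
$$
P(f(1+u),g_n+T)=\sum_j P_jT^j,\qquad P_j\in\K_0[u].
$$
As $n\to\infty$, the values $w^\rho(P_j)$ stay bounded below, $w^\rho(P_0)\to\infty$, and $P_1$ tends to $\iota(\frac{\partial P}{\partial T}(f,g))$. So for large $n$ the constant terms of $g_n$ and $P_1$ strictly dominate. Unless $P_0=0$, in which case $\iota(g)=g_n$, the number $\tau=w^\rho(P_0)-w^\rho(P_1)$ then satisfies
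$$
\tau>w(g),\qquad w^\rho(P_j)+j\tau>w^\rho(P_0)\quad (j\ge2).
$$

For any real valuation satisfying these conditions, the iteration $T\mapsto-P_1^{-1}(P_0+\sum_{j\ge2}P_jT^j)$, started at $0$, converges for the Gauss valuation. It also converges $u$-adically to $\iota(g)-g_n$. So $g$ is good for that valuation.

\emph{Step 4.} On any finite subset of $\K_0^*$, we can approximate $w$ by a divisorial valuation $v_0$ over $Z$. For each $g$ in the subset and a large $n$, choose $i$ with $iw(g_0)<nw(g)<(i+2)w(g_0)$. Adjoin $g^n/g_0^i$ and $g_0^{i+2}/g^n$ to $R$. Then take a component of $g_0=0$ on the normalization, and rescale its valuation.

Write $s=h\eta^m$, where $\eta=d\log f_1\wedge\dots\wedge d\log f_d$. Choose $v_0$ so that $h$, $g_0$, and a set of generators of $R$ are good for $v_0$, with values within $\rho$ of their $w$-values. Then $v=v_0^\rho\circ\iota$ is a valuation over $Z$ which agrees with $v_0$ on these elements. It is divisorial, since it is restricted from a divisorial valuation on the finite extension $\K_0(u)\iota(\K_0)$ of $\K_0(u)$.

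The derivation $\theta_i=f_i\partial/\partial f_i$ corresponds under $\iota$ to $(1+u_i)\partial/\partial u_i$. So $v(\theta_ig/g)\ge-\rho$ for all $g\ne0$. Comparing $\eta$ with a log form of value $0$ gives $v(\eta)\le d\rho$. On the other hand, $w(\eta)\ge-a$ by (\ref{e-w}), since $C^e\eta=\eta$. Therefore
$$
\epsilon m(w(g_0)-\rho)\le v(s)\le w(h)+\rho+md\rho\le w(s)+ma+\rho+md\rho .
$$
Now let $\rho\to0$.
\end{proof}

For each $n$, fix a finite set $\mathcal G_n$ of nonzero generators of the $R$-module $S_n$.

\begin{prop}\label{p-key}
For each $a\ge0$ there is an integer $\lambda>0$ with the following property. Let $\phi$ be an $a$-filtration and $N\ge1$. Assume that $\hat\phi(s)\le m/N$ for some $s\in cS$ of degree $m$. Then for each positive $n\le N$ divisible by $r$, there is $s_n\in\mathcal G_n$ with $\phi(s_n)<\lambda$.
\end{prop}
\begin{proof}
Let $w$ be given by Lemma \ref{l-val}. By Lemma \ref{l-div}, $w(g_0)\le(1+a)/\epsilon$. Since $g_0^ms\in R\omega^m$, we get $w(c)\le3(1+a)/\epsilon+1$.

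Write $q(n-1)=jm+i$ with $0\le i<m$, and expand
$$
s^jc^i=\sum_{0\le\alpha_l<q}\sigma_\alpha^qx^\alpha,\qquad\sigma_\alpha\in\K_{n-1}.
$$
By (\ref{e-sat}),
$$
c\sigma_\alpha=C^e\Big(s^jc^i\,g_0^{2q}\,\textstyle\prod_l x_l^{q-1-\alpha_l}\,\omega\Big)\in S_n .
$$
As $w(x_l)\ge0$, some $\alpha$ satisfies $w(\sigma_\alpha)\le w(s^jc^i)/q$. Letting $q\to\infty$, we find $s_n\in\mathcal G_n$ with
$$
\phi(s_n)\le w(s_n)\le w(c)+(n-1)w(s)/m\le 3(1+a)/\epsilon+2 .
$$
Any integer $\lambda$ exceeding this bound works.
\end{proof}

Note that $\lambda$ does not depend on $N$. Given $a$, we always put
\begin{equation}\label{e-N}
b=\binom{\lambda+d}{d+1},\qquad N=r(b+1).
\end{equation}
Vanishing to order $\lambda$ at a smooth point in dimension $d+1$ imposes $b$ linear conditions, while the proposition provides $b+1$ forms $s_n$.

\begin{constr}\label{c-filt}
Put $t=\omega^r$ and $\Omega=\omega\wedge d\log t$. Let $\Lambda\supset k$ be an algebraically closed field with a real valuation $\nu$ trivial on $k$, and let $\mu\in\R$. Let $o$ be a valuation on $\Lambda\otimes_k\K_0[t^{\pm1}]$ which is trivial on $\Lambda$ and nonnegative on each $S_{rn}$. Put $o(\omega^j\Phi)=j\,o(t)/r+o(\Phi)$.

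For $\Phi\in\Lambda\otimes\K_0[t^{\pm1}]$ and $F=\omega^{1-q}\Phi$, put $\tilde C^eF=C^e(\Phi\Omega)/\Omega$. This operator applies $C^e$ to the components of $F$ of degree $\equiv1-q$ mod $qr$, and kills the others. Assume that
\begin{equation}\label{e-o}
o(\tilde C^eF)\ge o(F)/q-a .
\end{equation}

Let $\mathcal N_m$ be the additive group generated by the elements $\xi\otimes s'$ with $s'\in S_l$, $l\equiv m$ mod $r$, and $\nu(\xi)>(m-l)\mu$. For $s\in S_m$ define
$$
\phi(s)=\sup\{o(F)\mid F\in s+\mathcal N_m\}.
$$
The groups $S_m\mathcal N_{m'}$ and $\mathcal N_m\mathcal N_{m'}$ lie in $\mathcal N_{m+m'}$. By (\ref{e-sat}), $\tilde C^e\mathcal N_{q(n-1)+1}\subset\mathcal N_n$ when $r\mid n$. So $\phi$ is an $a$-filtration.
\end{constr}

\section{Zariski decomposition}

For a divisorial valuation $v$ over $Z$, put
$$
\sigma(v)=\inf\{v(s/\omega^m)/m\mid m>0,\ s\in S_m\}\ \ge -v(g_0).
$$
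Replacing $s$ by $(cs^l)^r$ with $l\gg0$ shows that the infimum is unchanged if we require $s\in cS$ and $r\mid m$.

\begin{prop}\label{p-list}
There are $h_1,\dots,h_l\in\K_0^*$ and a multiple $r'$ of $r$ such that $r'\sigma(v)\in\{v(h_1),\dots,v(h_l)\}$ for every divisorial valuation $v$ over $Z$.
\end{prop}
\begin{proof}
\emph{Step 1.} Take $a=d+1$, and let $\lambda,b,N$ be as in (\ref{e-N}). Let $J\subset\K_0\otimes_k\K_0[t^{\pm1}]$ be the maximal ideal defined by the diagonal and $t=1$. The quotient by $J^\lambda$ has dimension $b$ over $\K_0$. So for each of the finitely many choices of $s_n\in\mathcal G_n$, $n=r,2r,\dots,N$, we can fix $g_n\in\K_0$, not all zero, with
$$
\textstyle\sum_n g_n\otimes s_n\in J^\lambda .
$$
Let $\mathcal M(v)$ be the finite set of numbers $v(g_n/g_{n'})/(n'-n)$, where $n\ne n'$ and $g_n,g_{n'}$ are nonzero coefficients of one of these relations. It is enough to show that $\sigma(v)\in\mathcal M(v)$ for $v=\ord_E$.

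We will prove that $\mu=\alpha/\beta$ belongs to $\mathcal M(v)$ whenever $\alpha$ and $\beta>0$ are integers with
$$
0\le\beta\sigma(v)-\alpha<1/N .
$$
If $\sigma(v)$ were irrational, there would be infinitely many such $\mu$. So $\sigma(v)$ is rational, and we can take $\mu=\sigma(v)$.

\emph{Step 2.} Choose $s\in cS$ of degree $m$ divisible by $r$ such that
$$
\beta v(s/\omega^m)-m\alpha\le m/N .
$$
Let $x\in E$ be a general closed point, with local coordinates $y_1,\dots,y_d$ such that $E=\{y_1=0\}$. Choose an injective local homomorphism $\gamma\colon\OO_x\to k[[\pi]]$ with $\gamma(y_1)=\pi$. Let $\Lambda$ be the algebraic closure of $k((\pi))$, with $\nu(\pi)=1$. As $x$ is general, $\nu(\gamma(g_n))=v(g_n)$ for all the coefficients in Step 1.

Let $o$ be the order of vanishing at the smooth $\Lambda$-point $z$ given by $\gamma$ and $t=1$. The operator $\tilde C^e$ is $q^{-1}$-linear and preserves the local ring at $z$. A monomial of degree $n$ in $d+1$ local parameters is divisible by the $q$-th power of one of degree $\ge n/q-(d+1)$. So (\ref{e-o}) holds. Let $\phi$ be the filtration of Construction \ref{c-filt}.

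\emph{Step 3.} We show that $\hat\phi(s)\le m/N$. Pass to the smooth cover $y^\beta=y_1$, and lift $\gamma$ by $y\mapsto\pi':=\pi^{1/\beta}$. For $s'\in S_n$, the function $\tilde s'=y^{-n\alpha}s'/\omega^n$ is regular at the point over $x$. This is because $\mu\le\sigma(v)$ and $x$ lies on no component of $\Div g_0$ other than $E$.

Let $F\in s^j+\mathcal N_{jm}$. Substitute $t=\tau(\pi'/y)^{r\alpha}$ and divide by $\pi'^{jm\alpha}$. A term $\xi\otimes s'$ of degree $n$ becomes $\xi\pi'^{(n-jm)\alpha}\tilde s'\tau^{n/r}$. So $F$ becomes a power series in $y,y_2,\dots,y_d,\tau-1$ over the valuation ring of a finite extension of $k((\pi))$. Its reduction is $\tilde s^j\tau^{jm/r}$.

The point $z$ lifts to a point with $\tau=1$, which reduces to the origin. Neither pullback nor reduction lowers the order of vanishing. Hence
$$
o(F)\le j\operatorname{mult}_0\tilde s=j(\beta v(s/\omega^m)-m\alpha)\le jm/N .
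$$

\emph{Step 4.} Proposition \ref{p-key} gives $s_n\in\mathcal G_n$ with $\phi(s_n)<\lambda$ for $n=r,2r,\dots,N$. The corresponding relation $F=\sum\gamma(g_n)\otimes s_n$ has $o(F)\ge\lambda$. Suppose that the minimum of $v(g_n)+n\mu$ is attained at a single $n$. Then $F/\gamma(g_n)\in s_n+\mathcal N_n$, so $\phi(s_n)\ge\lambda$, a contradiction. Thus the minimum is attained at least twice, and $\mu\in\mathcal M(v)$.
\end{proof}

\begin{prop}\label{p-ZD}
There are a normal variety $Y'$, projective and birational over $Z$, and a Cartier divisor $L$ on $Y'$, such that $v(L)=-r'\sigma(v)$ for all divisorial $v$ over $Z$. In particular, $S_{r'n}=H^0(Y',nL)\,\omega^{r'n}$ for all $n$.
\end{prop}
\begin{proof}
Choose $Y'$ so that each $h_i/h_j$ defines a morphism to $\PP^1$. Fix a closed point $x\in Y'$, and order the $h_i$ so that $h_{i+1}/h_i\in\OO_x$. Let $i$ be the largest index such that $r'\sigma(v)\ge v(h_i)$ for all $v$ whose centre contains $x$. Then $\mathfrak a_n=S_{r'n}\,\omega^{-r'n}h_i^{-n}\OO_x$ is an ideal.

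Suppose that the inequality is strict for one such $v$. Then $i<l$, and $v(\mathfrak a_n)$ grows linearly. By (\ref{e-izumi}), so does $v'(\mathfrak a_n)$ for every divisorial $v'$ centred at $x$. Proposition \ref{p-list} then gives $r'\sigma(v')\ge v'(h_{i+1})$ for all these $v'$. Their valuation rings intersect in $\OO_x$, so $S_{r'n}\,\omega^{-r'n}\subset h_{i+1}^n\OO_x$. This contradicts the choice of $i$.

Hence $r'\sigma(v)=v(h_i)$ whenever the centre of $v$ contains $x$. These functions $h_i$ are local equations of $-L$. The last claim holds because $S$ is defined by inequalities at divisorial valuations.
\end{proof}

From now on we replace $r$ by $r'$.

\section{Semi-ampleness and finite generation}\label{s-sa}

For a line bundle $L$ on $V$, let $\PP_V$ be the $\PP^1$-bundle compactifying $\LL_V$, and let $H\simeq V$ be the section at infinity. Then $H|_H=L$ and $H^0(\PP_V,nH)=\bigoplus_{i=0}^nH^0(V,L^i)$.

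\subsection{A numerical condition}\label{ss-P}
We say that $(V,L)$ has \emph{property} (P) if there are an ample divisor $G$ on $\PP_V$ and an integer $m_0>0$ such that, for each closed point $\zeta\in\LL_V$, there are ideal sheaves $\bb_m$, $m\ge1$, satisfying:
\begin{enumerate}
\item $\bb_{lm}\subset\bb_m^l$ for all $l,m$;
\item $\OO(mH+G)\otimes\bb_m$ is globally generated;
\item the zero set of $\bb_m$ is disjoint from $H$;
\item $\bb_{m_0}\subset\mathfrak m_\zeta$.
\end{enumerate}
This property passes to closed subschemes of $V$.

\begin{prop}\label{p-P}
Let $V$ be a projective $k$-scheme. If $(V,L)$ has property (P), then $L$ is semi-ample.
\end{prop}
\begin{proof}
\emph{Step 1.} By Noetherian induction and \ref{ss-sa}, we may assume that $V$ is reduced of positive dimension, and that $L$ is semi-ample on each proper closed subset. By (2) and (3), $L$ is nef, hence so is $H$.

Let $M$ be an $n$-dimensional variety finite over $\PP_V$, and let $\zeta_i$ be distinct isolated zeros of $\bb_m\OO_M$. Then the multiplicities of this ideal satisfy
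\begin{equation}\label{e-bezout}
\textstyle\sum_i e(\bb_m\OO_{M,\zeta_i})\le(mH+G)^n\cdot M .
\end{equation}
Indeed, blow up the part of the ideal supported at the $\zeta_i$. By (2) and the nefness of $mH+G$, subtracting the exceptional divisor from $mH+G$ leaves a nef divisor.

\emph{Step 2.} We show that $L$ is semi-ample on $V^\nu$. If $V$ is reducible, this holds by induction. If $V$ is irreducible and $L$ is big, it follows from Keel's theorem. So assume that $V$ is irreducible and that $H^{\dim V+1}=L^{\dim V}=0$.

Let $\zeta\in\LL_V$ be very general. By (1), (4) and (\ref{e-bezout}), $\zeta$ is not an isolated zero of $\bb_{lm_0}$ for large $l$. By (3), $\zeta$ then lies on a complete curve in $\LL_V$. On the normalization of this curve, $L^{-1}$ has a nonzero section, so $L$ is trivial there.

Spreading out, flattening, and taking an alteration of the base [\ref{dJ}], we get the following: a normal projective variety $\mathcal C$ dominating $V$, and an equidimensional contraction $\mathcal C\to T$ of relative dimension one onto a smooth variety. On the generic fibre, $L$ is trivial and the map to $V$ is finite. Since $L$ is nef, Zariski's lemma over the codimension one points of $T$ shows that $L|_{\mathcal C}$ is $\Q$-linearly equivalent to the pullback of some $L_T$.

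The preimage of an ample divisor of $V$ has a component dominating $T$. By induction, $L$ is semi-ample on this component. So $L_T$ is semi-ample, and hence so is $L$ on $\mathcal C$ and on $V^\nu$.

\emph{Step 3.} We use the notation of \ref{ss-sa}, and put $n=\dim\hat V$. For each $n$-dimensional component of $\hat V$, choose a subvariety of $\LL_{V^\nu}$ which dominates it and is generically finite over it. Let $M$ be their union, and $\overline M$ its closure in $\PP_{V^\nu}$. Let $k_0\subset k$ be a countable algebraically closed field of definition for these data. Let $y_1\in\hat V(k)$ be generic over $k_0$ in an $n$-dimensional component. We claim that the class of $y_1$ has at most $(2m_0)^nH^n\cdot\overline M$ elements.

Take distinct points $y_1,\dots,y_j$ in the class. They have the same algebraically closed field of definition over $k_0$, so each is generic in an $n$-dimensional component. Choose $\zeta_i\in M(k)$ over $y_i$. The images of the $\zeta_i$ in $\LL_V$ are joined by chains of complete curves defined over that same field.

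Spreading out gives a smooth $n$-dimensional variety $Q$, a point $y\in Q(k)$, and flat quasi-finite maps $\psi_i\colon Q\to M$ with $\psi_i(y)=\zeta_i$. The induced $k(Q)$-points of $\LL_V$ are joined by chains of images of smooth complete geometrically connected curves, meeting at rational points. These curves lie over non-closed points of $\hat V$.

Let $d_i$ be the length at $y$ of the fibre of $\psi_i$, and renumber so that $d_1$ is the largest. Take the ideals $\bb_m$ attached to the image of $\zeta_1$. Their zero sets are complete, so they lie over finite subsets of $\hat V$ and miss the curves in the chains.

Let $v$ be a divisorial valuation over $Q$. We show that
$$
u_i=\sup_m v(\psi_i^*\bb_m)/m
$$
does not depend on $i$. It is enough to compare two rational points $P,P'$ of one curve in a chain. Fix $m$. Take a regular projective model of the curve over the valuation ring of $v$, which maps to $\PP_V$ and on which $\bb_m$ is invertible. Let $E_{lm}$ be the divisorial part of the pullback of $\bb_{lm}$. It is vertical, and $E_{lm}\ge lE_m$ by (1).

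As $H$ is nef and has degree $0$ on the generic fibre, it is numerically trivial on the special fibre. So $G-E_{lm}$ is nef on that fibre by (2). By Zariski's lemma, $E_{lm}$ differs from a multiple of the fibre by a divisor bounded independently of $l$. Therefore
$$
v(P'^*\bb_{lm})\ge E_{lm}\cdot P'= E_{lm}\cdot P+O(1)\ge l\,v(P^*\bb_m)+O(1).
$$
Letting $l\to\infty$ and using symmetry shows that the $u_i$ are equal.

Apply this to the finitely many Rees valuations of $\mathfrak q=\psi_1^*\mathfrak m_{\zeta_1}\subset\OO_{Q,y}$. By (1) and (4), for sufficiently divisible $m$, each $\psi_i^*\bb_m$ lies in the integral closure of $\mathfrak q^{m/2m_0}$. Hence
$$
d_i\,e(\bb_m\OO_{M,\zeta_i})\ge(m/2m_0)^n\,e(\mathfrak q)=(m/2m_0)^nd_1 .
$$
Since $d_i\le d_1$, the claim follows from (\ref{e-bezout}) as $m\to\infty$.

\emph{Step 4.} Let $\mathcal R'$ be the union of the $n$-dimensional components of $\mathcal R_0$. Since $\hat V$ is normal, all composites of $\mathcal R'$ with itself have pure dimension $n$. By Step 3 they have only finitely many components altogether. Let $\mathcal R''$ be their union.

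Let $W$ be the union of the vertices of $\hat V$ and the projections of the other components of $\mathcal R_0$. Then $W'=W\cup\mathcal R''(W)$ is closed, $\mathbb G_m$-invariant, of dimension $<n$, and a union of classes. Outside $W'$ the classes are those of $\mathcal R''$, so they have bounded size.

Away from the zero section, $g^{-1}W'$ is the preimage of $\LL_{V'}$ for a proper closed subset $V'\subset V$. By induction, $\LL_{V'}$ is proper over an affine scheme of finite type. The preimage of a class in $W'$ not containing a vertex lies over a single point of this scheme, and is a union of connected components of the fibre. So these classes also have bounded size. Now apply Lemma \ref{l-glue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-fg}]
Let $Y',L$ be as in Proposition \ref{p-ZD}. Let $V\to Y'$ be a projective generically \'etale alteration with $V$ smooth [\ref{dJ}]. It is enough to show that $(V,L)$ has property (P). Then, by Proposition \ref{p-P} and \ref{ss-sa}, $L$ is semi-ample on the closed fibres of $V\to Z$, hence on $V$, hence on $Y'$.

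View $\K_0(t)$ as a subfield of $k(\LL_V)$, so that the elements of $S_{rn}$ are regular functions on $\LL_V$. Let $\zeta\in\LL_V$ be a closed point, and let $o$ be the restriction of $\ord_\zeta$ to $\K_0(t)$. By (\ref{e-cartier}), inequality (\ref{e-o}) holds for any $a\ge\max\{0,o(\Omega)-o(t)/r\}$.

Log forms pull back to log forms, so $o(\Omega)$ is at most $d+1$ plus the multiplicity at $\zeta$ of the divisor of $\Omega$ on $\LL_V$. This multiplicity and $|o(t)|$ are bounded as $\zeta$ varies. So we can choose $a$, and with it $\lambda,b,N$, independently of $\zeta$.

Apply Construction \ref{c-filt} with $\Lambda=k$ and $\mu=-1$. Then $\mathcal N_m$ consists of sums of terms of degree $<m$. We claim that $\hat\phi(s)>m/N$ for every $s\in cS$ of degree $m$. Otherwise, Proposition \ref{p-key} gives $b+1$ forms $s_n$ of different degrees with $\phi(s_n)<\lambda$. Some nontrivial linear combination of them has $o\ge\lambda$, and its term of highest degree gives a contradiction.

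Let $\mathfrak a_n$ be the base ideal of
$$
\{F\in H^0(\PP_V,nH)\mid\ord_\zeta F\ge rn/N\}.
$$
These ideals form a graded sequence. By the claim, a power of any $s\in cS$ of degree divisible by $r$ is the restriction to $H$ of such an $F$. Since $v(L)=-r\sigma(v)$ for all divisorial $v$, it follows that $\inf_n\ord_x(\mathfrak a_n)/n=0$ at each closed point $x\in H$.

Let $\bb_m=\tau(\mathfrak a_\bullet^m)$ be the asymptotic test ideal on the smooth variety $\PP_V$ (see [\ref{Mustata}]). Condition (1) is subadditivity. Condition (3) holds because $\tau(\mathfrak a^\alpha)$ is trivial at $x$ when $\alpha\ord_x\mathfrak a<1$. We have $\ord_\zeta\bb_m\ge rm/N-(d+1)$, which gives (4) with $m_0$ independent of $\zeta$.

For (2), let $A$ be very ample and let $K$ be a canonical divisor on $\PP_V$. Take $n$ sufficiently divisible, $q\gg0$, and $j=\lceil mq/n\rceil$. By the trace map, $\bb_m\otimes\OO(K+mH+(d+2)A)$ is a quotient of a direct sum of copies of
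$$
F^e_*\OO\big(K+(mq-nj)H+q(d+2)A\big).
$$
As $mq-nj$ is bounded, this sheaf is $0$-regular with respect to $A$ by Serre vanishing. So it is globally generated. Thus (2) holds with $G=K+lA$ for a fixed $l\gg0$.
\end{proof}

\section{Flips in arbitrary dimension}\label{s-any}

\subsection{Setting}\label{ss-flip}
Let $(X,B)$ be lc, and let $X\to Z=\Spec R$ be a projective birational contraction with $-(K_X+B)$ ample. Let $\Sigma\subset Z$ be the image of the exceptional locus, let $I$ be its ideal, and identify $U=Z\setminus\Sigma$ with its preimage in $X$. Let $B_Z$ be the pushdown of $B$. Choose $r$ so that $-r(K_X+B)$ is very ample.

Let $S^0_m=H^0(Z,\lfloor m(K_Z+B_Z)\rfloor)$. For nonzero $s\in S^0_m$, put $D_s=\Div s+mB$ on $X$. If $\theta$ is a section of $-r(K_X+B)$, then $s^r\theta^m\in R$. So $D_s\ge0$, and $S^0=\mathcal R(K_X+B/Z)$.

\begin{lem}\label{l-slack}
There is $\epsilon>0$ such that $v(s)\ge\epsilon m\,v(I)$ for all $s\in S^0_m$ and all divisorial $v$ over $Z$.
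\end{lem}
\begin{proof}
By (\ref{e-disc}), it is enough to bound $v(D_s)$ from below by a positive multiple of $m\,v(\mathfrak p)$, for each minimal prime $\mathfrak p$ of $I$.

The fibre over $\mathfrak p$ has positive dimension. Choose divisorial valuations $v_1,v_2$ centred at two different closed points of it. Choose a section $\theta$ vanishing at the second point but not at the first. By (\ref{e-izumi}), there is $\epsilon_1>0$, independent of $s$, such that
$$
r\,v_1(D_s)=v_1(s^r\theta^m)\ge\epsilon_1v_2(s^r\theta^m)\ge\epsilon_1m\,v_2(\theta).
$$

Using (\ref{e-izumi}) again, there is $\epsilon_2>0$ with $s^r\theta'^m\in\mathfrak p^{\lfloor\epsilon_2m\rfloor}$ for every section $\theta'$. Given $v$, choose $\theta'$ not vanishing at its centre, and apply this to the powers of $s$. We get $r\,v(D_s)\ge\epsilon_2m\,v(\mathfrak p)$.
\end{proof}

Assume now that $(U,B|_U)$ has a log resolution, and extend it to a proper birational morphism $Y\to Z$ with $Y$ normal. Let $T_1,\dots,T_l$ be the prime divisors on $Y_U$ with log discrepancy $0$. For rational $\delta\in(0,1)$, let $S^\delta_m\subset S^0_m$ consist of the forms with logarithmic order $\ge\delta m$ along each $T_i$.

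\begin{lem}\label{l-delta}
The algebra $S^\delta$ satisfies the hypothesis of Theorem \ref{t-fg}. In particular, it is finitely generated.
\end{lem}
\begin{proof}
The algebra belongs to the boundary on $Y$ with coefficient $1-\delta$ along the $T_i$, coefficient $1$ along the other exceptional divisors, and the coefficients of $B_Z$ elsewhere. There is a rational $\epsilon_1\in(0,1)$ such that each $s\in S^\delta_m$ has logarithmic order $\ge\epsilon_1m$ along every prime divisor of $Y_U$. Along divisors outside the snc divisor of the resolution, the order is $\ge m$.

Fix $g\in R\setminus\{0\}$. Cover $Y$ by finitely many affine open sets $Y^0$. Cover each $Y^0\cap Y_U$ by finitely many sets $\{h\ne0\}$, $h\in\OO(Y^0)$, carrying \'etale coordinates $y_1,\dots,y_d$ such that $y_1\cdots y_d$ vanishes on the snc divisor. Below, $A$ denotes constants independent of $v$ and $s$.

A power of $I$ lies in the ideal generated by the functions $h$ on $Y^0$. So, given $v$, we can choose $Y^0$ containing its centre, and $h$ with $v(h)\le A\,v(I)$. Write $dy=dy_1\wedge\dots\wedge dy_d$, and let $\eta=dy/(y_1\cdots y_d)$. After replacing $s$ by a power, the function $s\,\eta^{-m}(y_1\cdots y_d)^{-\epsilon_1m}$ is regular on $\{h\ne0\}$, with poles of order $\le Am$ on $Y^0$. Since $v(\eta)\ge0$, we get
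$$
v(s)/m\ge\epsilon_1v(dy)-A\,v(I).
$$

By \ref{ss-cartier}, $C^e(gg'dy)=dy$ for some fixed $e$ and some $g'$ regular on $\{h\ne0\}$. So (\ref{e-cartier}) gives
$$
v(g)\le(q-1)v(dy)+A\,v(I).
$$
These two inequalities and Lemma \ref{l-slack} give $v(g)\le A\,v(s)/m$.
\end{proof}

\subsection{Dimension four}\label{ss-four}
Suppose that $\dim X\le4$, and let $z\in\Sigma$ be a closed point. Then $\Spec\OO_{Z,z}\setminus\Sigma$ is excellent of dimension $\le3$, so the pair has a log resolution over it. Extend this to a proper birational model of $Z$. The points of $U$ over which the model is not a log resolution form a closed subset whose closure in $Z$ misses $z$. So $(U,B|_U)$ has a log resolution after shrinking $Z$ around $z$.

\begin{proof}[Proof of Theorem \ref{t-any}]
The statement is local on $Z$. By \ref{ss-four}, we may assume that $(U,B|_U)$ has a log resolution. As this pair is klt, there are no divisors $T_i$. So $S^0=S^\delta$, and Lemma \ref{l-delta} applies.
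\end{proof}

\section{Special termination}

In the rest of the paper, $p>3$ and $Z$ is affine.

\subsection{Sequences of models}\label{ss-seq}
Let $\delta_1>\delta_2>\cdots$ be rational numbers tending to $0$. Let $(F_i,B_i)$ be pairs, projective over $Z$ and birational to each other over $Z$, with $\Q$-Cartier divisors $H_i$. Put $D_i(\delta)=K_{F_i}+B_i+\delta H_i$. We call this a \emph{scaling sequence} if each $D_i(\delta_i)$ is semi-ample and
$$
D_i(\delta_j)\ge D_j(\delta_j)\quad\text{for all } i,j .
$$
Let $Q$ be a prime divisor on some model. Its coefficient in $D_i(\delta)$ is an affine function $\ell_i(\delta)$. We record two consequences.

(i) For $i<j$, the function $\ell_i-\ell_j$ is $\ge0$ at $\delta_j$ and $\le0$ at $\delta_i$. So $a(Q,F_i,B_i)\le a(Q,F_j,B_j)$, with equality only if $\ell_i=\ell_j$.

(ii) The divisor $N_j=D_1(\delta_j)-D_j(\delta_j)$ is effective and anti-nef$/F_1$. Hence its support is the preimage of a closed subset $\Sigma_j\subset F_1$. If the centre of $Q$ lies in $\Sigma_j$, then $a(Q,F_j,B_j)>a(Q,F_1,B_1)$ by (i). If it lies in none of the $\Sigma_j$, then $\ell_j=\ell_1$ for all $j$. Indeed, $\ell_j-\ell_1$ then vanishes at $\delta_j$ and is $\ge0$ at $\delta_1$ and $\delta_{j+1}$.

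We say that a semi-ample $\Q$-divisor $M$ on some model is the \emph{moving part} of $D$ if $M\le D$ and sufficiently divisible multiples of $M$ and $D$ have the same sections. It is unique up to pullback.

\begin{lem}\label{l-linear}
Let $(F,B)\to Z$ be as in Theorem \ref{t-3}, and let $M$ be a semi-ample $\Q$-divisor on $F$. Then there are $\Q$-divisors $D',M'$ on some model such that $D'+tM'$ is the moving part of $K_F+B+tM$ for all small rational $t\ge0$.
\end{lem}
\begin{proof}
We may assume that $(F,B)$ is $\Q$-factorial dlt, and that $M\ge0$ contains no lc centre. Run a terminating LMMP$/Z$ on $K_F+B$, and let $V$ be the ample model. For small $t_1>0$, the pair $(F,B+t_1M)$ is dlt and all these steps are negative for it.

Next run a terminating LMMP$/V$ for this new pair. Let $D',M'$ be the birational transforms of $K_F+B$ and $M$ on the output. Then $D'$ is the pullback of an ample divisor on $V$, and $M'$ is semi-ample$/V$. So $D'+tM'$ is semi-ample for small $t\ge0$. For such $t$, every step is non-positive for $K_F+B+tM$.
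\end{proof}

\begin{prop}\label{p-st}
Let $(F_i,B_i,H_i)$ be a scaling sequence of lc pairs of dimension $\le3$, and let $U\subset Z$ be an open set meeting their image. Assume that
\begin{enumerate}
\item the coefficients of the $B_i$ lie in a fixed DCC set;
\item the triples are identified over $U$, and $K_{F_i}+B_i\sim_\Q0/U$;
\item every lc centre of $(F_i,B_i)$ meets the preimage of $U$.
\end{enumerate}
Then the pullbacks of $K_{F_i}+B_i$ and of $H_i$ are independent of $i\gg0$.
\end{prop}
\begin{proof}
We use induction on the dimension, and we freely drop finitely many terms and renumber. If the image in $Z$ is a point, there is nothing to prove by (2).

For each lc centre of $(F_1,B_1)$, choose an lc place $P$ with that centre. By (2) and (3), it is an lc place of every $(F_i,B_i)$. After adding the same $\Q$-principal divisor to all the $H_i$, we may assume that $\ord_PH_i=0$. Extract $P$ over each $F_i$ as in \ref{ss-extract}, and apply adjunction to its normalization.

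The result is a scaling sequence satisfying (1) and (2). It also satisfies (3) by \ref{ss-adj}, since $(F_i,B_i)$ stays lc after adding a small multiple of the ideal of $Z\setminus U$. By induction we may assume that every $N_j$ restricts to zero on each such $P$. So the sets $\Sigma_j$ are disjoint from the non-klt locus of $(F_1,B_1)$.

There are only finitely many prime divisors $Q$ with $a(Q,F_1,B_1)\le1$ whose centre lies in some $\Sigma_j$. Indeed, the exceptional ones are centred in the klt locus, and the others lie over $Z\setminus U$. By (1) and \ref{ss-seq}(i), each such $Q$ either lies on only finitely many $F_i$, or has eventually constant log discrepancy. Together with \ref{ss-seq}(ii), this allows us to assume that $\ell_j$ is independent of $j$ for every divisor lying on some $F_i$.

Now $N_j$ is exceptional$/F_j$, so $D_j(\delta_j)$ is the moving part of $D_1(\delta_j)$. Apply Lemma \ref{l-linear} with $M=D_1(\delta_1)$. It shows that the moving part of $D_1(\delta)$ is an affine function $D'(\delta)$ for small $\delta$. For large $j$, we have $D_j(\delta)\ge D'(\delta)$ at $\delta_{j-1}$ and $\delta_{j+1}$, with equality at $\delta_j$. Hence $D_j(\delta)=D'(\delta)$ for all $\delta$.
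\end{proof}

\section{Existence of log canonical flips}\label{s-lc}

\subsection{Minimal branches}
Let $(F,B)$ be lc of dimension $\le3$, and let $F\to V$ be a projective contraction with $K_F+B\sim_\Q0/V$. Let $y\in V$ be a closed point. A \emph{branch} is an irreducible component of the preimage in $\Spec\OO^h_{V,y}$ of $V$, or of the image of an lc centre. Let $\Gamma(F,y)$ be the intersection of all the branches. It depends only on the crepant birational class of $(F,B)$.

An lc place $P$ gives by adjunction an lc pair $(P,B_P)$, well defined up to crepant birational equivalence. Let $P\to V_P\to V$ be the Stein factorization.

\begin{lem}\label{l-branch}
The set $\Gamma(F,y)$ is a branch. If $P$ is an lc place and $y'\in V_P$ lies over $y$, then $\Gamma(P,y')$ maps onto $\Gamma(F,y)$.
\end{lem}
\begin{proof}
If no lc centre meets the fibre over $y$, there is nothing to prove. Otherwise take $P$ and $y'$ as in the statement. By induction on the dimension, $\Gamma(P,y')$ is a branch. A log resolution shows that lc centres of $(P,B_P)$ map onto lc centres of $(F,B)$. So the image of $\Gamma(P,y')$ is a branch. It remains to show that it lies in every branch.

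After an \'etale base change, we may assume that $y'$ is the only point of $V_P$ over $y$, and that the given branch is the germ of the image $V'$ of an lc place $P'$. We may also assume that the image of $P$ is not contained in $V'$. In particular, $P'$ is vertical$/V$.

Take a $\Q$-factorial dlt model containing $P'$. The divisor $-P'$ is linearly equivalent$/V$ to an effective one. So by Theorem \ref{t-3} there is a terminating LMMP$/V$ on $K_F+B-\frac12P'$. It is crepant for $K_F+B$, and it does not contract $P'$. On the output, $-P'$ is nef$/V$, so $P'$ contains the whole fibre over $y$.

Now extract $P$. The centre of $P$ is not inside $P'$, so the pullback of $P'$ is its birational transform. Thus $P'$ is still $\Q$-Cartier and contains the fibre. Hence $P\cap P'$ has a component of codimension $2$ meeting the fibre, and this has coefficient $1$ in $B_P$. Its image in $V_P$ passes through $y'$ and maps into $V'$. So $\Gamma(P,y')$ maps into $V'$.
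\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
The statement is local on $Z$. By \ref{ss-four}, we may use the notation and the results of Section \ref{s-any}. Choose rational numbers $1>\delta_1>\delta_2>\cdots$ tending to $0$.

\emph{Step 1. Construction of models.} By Lemma \ref{l-delta} and \ref{ss-proj}, the model $X^\delta=\Proj S^\delta$ is projective over $Z$, and its exceptional divisors are among $T_1,\dots,T_l$. On any such model, write $T$ for the sum of those of $T_1,\dots,T_l$ which lie on it. Write $B$ for the birational transform of $B_Z$ plus the reduced exceptional divisor. Then $K+B-\delta T$ is ample on $X^\delta$.

Over $U$, the model $X^\delta$ is the $\Proj$ of the algebra of the ideals
$$
\{g\in\OO_U\mid\ord_{T_j}g\ge m\text{ for all } j\}.
$$
So over $U$ it is independent of $\delta$, it is crepant to $(U,B|_U)$, and $T$ is $\Q$-Cartier.

On each affine open subset of $X^{\delta_i}$, the algebra of $K+B-\delta_iT$ satisfies the hypothesis of Theorem \ref{t-fg}. Indeed, in divisible degrees it is generated by $S^{\delta_i}$, and every nonzero function on the open set divides a nonzero element of $R$. The subalgebra belonging to $K+B-\delta'T$, with $\delta_i<\delta'<1$, then satisfies the hypothesis too.

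Its $\Proj$ is a small morphism $X_i\to X^{\delta_i}$, which is an isomorphism over $U$, such that $-T$ is $\Q$-Cartier and relatively ample. We write $B_i$ for the boundary $B$ on $X_i$. Then $K_{X_i}+B_i-\delta T$ is ample for $\delta$ slightly larger than $\delta_i$.

The triples $(X_i,B_i,-T)$ form a scaling sequence, because the elements of $S^{\delta_j}$ are sections of multiples of $K_{X_i}+B_i-\delta_jT$. The difference $(K_X+B)-(K_{X_i}+B_i)$ is anti-nef and exceptional over $X_i$, so it is effective by the negativity lemma. Hence $(X_i,B_i)$ is lc. Since all exceptional divisors have coefficient $1$ in $B_i$, we also have
$$
\mathcal R(K_{X_i}+B_i/Z)=S^0 .
$$
So it is enough to show that $K_{X_i}+B_i$ is semi-ample for some $i$.

\emph{Step 2. Removing lc centres over $\Sigma$.} The components of $T$ are the same on all the $X_i$, since they meet the preimage of $U$. Fix one, let $F_i$ be its normalization on $X_i$, and define $B_{F_i}$ by adjunction. Adding a fixed principal divisor to $-T$ and restricting gives a scaling sequence of lc $3$-fold pairs. It satisfies conditions (1) and (2) of Proposition \ref{p-st}. We show that (3) holds for $i\gg0$.

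Let $Q$ be an lc place of $(F_1,B_{F_1})$ lying over $\Sigma$, and let $\xi\in X_1$ be the generic point of its image. Let $\Sigma_j\subset X_1$ be the closed sets of \ref{ss-seq}(ii). Suppose that $\xi$ lies in none of them. For each divisorial $v$ whose centre on $X_1$ contains $\xi$, formula (\ref{e-disc}) and Lemma \ref{l-slack} give
$$
a(v,X_1,B_1-\delta_jT)=a(v,X_j,B_j-\delta_jT)=\inf_{m>0,\ s\in S^{\delta_j}_m}\frac{v(s)}m\ge\epsilon\,v(I).
$$
Letting $j\to\infty$, we get $a(v,X_1,B_1)\ge\epsilon v(I)$. By \ref{ss-adj}, $a(Q,F_1,B_{F_1})>0$, a contradiction.

So $\xi\in\Sigma_j$ for some $j$. By \ref{ss-seq}, every lc place with the same centre as $Q$ has positive log discrepancy for $(F_i,B_{F_i})$ when $i\ge j$. The pair $(F_1,B_{F_1})$ has finitely many lc centres, and no new lc places appear. This proves (3) for $i\gg0$.

\emph{Step 3. Nefness.} By Proposition \ref{p-st}, we can fix $i$ so large that, on every component of $T$, condition (3) holds and $K_{X_i}+B_i-\delta_jT$ is nef for all $j\ge i$. Then $K_{X_i}+B_i$ is nef on $T$. If $C$ is a complete curve not contained in $T$, then
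$$
(K_{X_i}+B_i)\cdot C\ge(K_{X_i}+B_i-\delta_iT)\cdot C\ge0 .
$$
So $K_{X_i}+B_i$ is nef$/Z$. Let $L$ be a sufficiently divisible multiple of it.

Since $K_{X_i}+B_i-\delta T$ is ample for some $\delta>0$, the locus $\mathbb E(L)$ on each closed fibre of $X_i\to Z$ lies in $T$. By \ref{ss-sa}, it is enough to show that $L|_T$ is semi-ample. By Theorem \ref{t-3}, $L$ is semi-ample on $T^\nu$. So by Lemma \ref{l-glue}, it remains to bound the classes of the gluing relation.

\emph{Step 4. The relation is generated in codimension one.} Let $x\in T$ be a closed point. The ring $\hat\OO_{X_i,x}$ is a domain of dimension $4$, and $T$ is set-theoretically cut out by one equation. By Grothendieck's connectedness theorem [\ref{SGA2}, XIII, 2.1], any two formal branches of $T$ at $x$ are linked by a chain of formal branches meeting in dimension $2$. So the gluing relation is generated by the $2$-dimensional components of $T^\nu\times_TT^\nu$.

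Let $P$ be the normalization of such a component. At the generic point of its image, $(X_i,B_i)$ is an lc surface germ on which $T$ has two geometric branches. So $T$ has a node there, and $B_i=T$ [\ref{Kollar}, 2.31]. Each projection therefore maps $P$ birationally onto a divisor with coefficient $1$ in $B_{T^\nu}$. The two resulting differents on $P$ agree, since the two residue maps at a node agree up to sign (cf. [\ref{Kollar}, 5.12]).

\emph{Step 5. The classes are bounded.} Let $T^\nu\to V$ be the contraction defined by $L$, and let $\hat V=\Spec\bigoplus_n H^0(T^\nu,nL)$. The image of the zero section in $\hat V$ is a union of classes and is finite over $Z$. So these classes have bounded size. Its complement is a $\mathbb G_m$-torsor over $V$.

Over $U$, the bundle $L$ is pulled back from a line bundle on $U$. This gives a finite map $\hat V_U\to\LL_U$. Let $n$ bound the number of points in its geometric fibres.

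Let $\Lambda$ be the algebraic closure of $k((\pi))$, and let $\OO_\Lambda$ be its valuation ring. Let $\hat y$ be a closed point of the torsor, lying over $y\in V$. Consider the arcs $\Spec\OO_\Lambda\to\hat V$ such that

$\bullet$ the closed point maps to $\hat y$,

$\bullet$ the projection to $V$ factors through $\Gamma(T^\nu,y)$, and

$\bullet$ the generic point lies over $U$.

Let $\mathcal A(\hat y)\subset\LL_U(\Lambda)$ be the set of images of their generic points. It is not empty: $\Gamma(T^\nu,y)$ is a branch by Lemma \ref{l-branch}, and no branch lies over $\Sigma$ by Step 2.

Let $P$ be as in Step 4. Its two projections induce finite maps $\hat V_P\to\hat V$, which have the same composite to $\LL_U$ over $U$. Suppose that they send $\hat y'$ to $\hat y_1$ and $\hat y_2$. By Lemma \ref{l-branch}, $\Gamma(P,y')$ maps finitely onto both $\Gamma(T^\nu,y_1)$ and $\Gamma(T^\nu,y_2)$. Arcs lift along these maps because $\Lambda$ is algebraically closed. Hence $\mathcal A(\hat y_1)=\mathcal A(\hat y_2)$.

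By Step 4, $\mathcal A$ is therefore constant on each class. Fix an element of this set. It has at most $n$ preimages in $\hat V(\Lambda)$, and each of them extends to at most one arc. So the class has at most $n$ elements.

Thus $L$ is semi-ample, and $S^0=\mathcal R(K_X+B/Z)$ is finitely generated. By \ref{ss-proj}, $X^+=\Proj S^0$ has no exceptional divisor over $Z$, and $K_{X^+}+B^+$ is ample$/Z$. If $X\to Z$ is small, this is the flip.
\end{proof}

\begin{rem}\label{r-real}
If $X$ is $\Q$-factorial and $X\to Z$ is small and extremal, then the flip in Theorem \ref{t-main} also exists when $B$ is an $\R$-boundary.

Write $B$ as an affine combination of rational boundaries $B_j\le B$ close to $B$, and let $X_j^+$ be their flips. We have $K_X+B_j=t_j(K_X+B_1)+N_j$ with $t_j>0$ and $N_j\equiv0/Z$. On a common model, consider
$$
t_j(K_{X_1^+}+B_1^+)+N_j-(K_{X_j^+}+B_j^+).
$$
It is exceptional$/Z$, nef$/X_j^+$, and anti-nef$/X_1^+$. So it is zero by the negativity lemma. Thus the maps to $X_1^+$ and $X_j^+$ contract the same curves, and all the $X_j^+$ coincide. On this model, $K+B^+$ is $\R$-Cartier and numerically a positive multiple of $K+B_1^+$ over $Z$. So it is ample$/Z$.
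\end{rem}

\section*{References}
\begin{enumerate}
\renewcommand{\labelenumi}{[\arabic{enumi}]}
\item\label{Berkovich} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields.} Amer. Math. Soc., 1990.
\item\label{BWX} F. Bernasconi, J. Witaszek, Z. Xu, \emph{Abundance for threefolds in characteristic $p>42$.} arXiv:2610.10439.
\item\label{B-lc} C. Birkar, \emph{Existence of log canonical flips and a special LMMP.} Publ. Math. IH\'ES 115 (2012).
\item\label{B} C. Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$.} Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\item\label{BCHM} C. Birkar, P. Cascini, C. Hacon, J. M$^{\rm c}$Kernan, \emph{Existence of minimal models for varieties of log general type.} J. Amer. Math. Soc. 23 (2010).
\item\label{Canton} E. Canton, \emph{Berkovich log discrepancies in positive characteristic.} arXiv:1711.03002.
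\item\label{CT} P. Cascini, H. Tanaka, \emph{Relative semi-ampleness in positive characteristic.} Proc. London Math. Soc. 121 (2020).
\item\label{CJS} V. Cossart, U. Jannsen, S. Saito, \emph{Desingularization: invariants and strategy.} Lecture Notes in Math. 2270, 2020.
\item\label{CP} V. Cossart, O. Piltant, \emph{Resolution of singularities of arithmetical threefolds.} J. Algebra 529 (2019).
\item\label{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations.} Publ. Math. IH\'ES 83 (1996).
\item\label{Fujino} O. Fujino, \emph{Finite generation of the log canonical ring in dimension four.} Kyoto J. Math. 50 (2010).
\item\label{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2).} North-Holland, 1968.
\item\label{HW5} C. Hacon, J. Witaszek, \emph{The minimal model program for threefolds in characteristic five.} arXiv:1911.12895.
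\item\label{HW4} C. Hacon, J. Witaszek, \emph{On the relative minimal model program for fourfolds in positive and mixed characteristic.} Forum Math. Pi 11 (2023).
\item\label{HX-lc} C. Hacon, C. Xu, \emph{Existence of log canonical closures.} Invent. Math. 192 (2013).
\item\label{HX} C. Hacon, C. Xu, \emph{On the three dimensional minimal model program in positive characteristic.} J. Amer. Math. Soc. 28 (2015).
\item\label{HNT} K. Hashizume, Y. Nakamura, H. Tanaka, \emph{Minimal model program for log canonical threefolds in positive characteristic.} Math. Res. Lett. 27 (2020).
\item\label{Keel} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic.} Ann. of Math. 149 (1999).
\item\label{Kollar-q} J. Koll\'ar, \emph{Quotients by finite equivalence relations.} In: Current developments in algebraic geometry, MSRI Publ. 59, 2012.
\item\label{Kollar} J. Koll\'ar, \emph{Singularities of the minimal model program.} Cambridge Univ. Press, 2013.
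\item\label{Mustata} M. Musta\c{t}\u{a}, \emph{The non-nef locus in positive characteristic.} In: A celebration of algebraic geometry, Clay Math. Proc. 18, 2013.
\item\label{Rees} D. Rees, \emph{Izumi's theorem.} In: Commutative algebra, MSRI Publ. 15, 1989.
\item\label{Shokurov} V. V. Shokurov, \emph{Prelimiting flips.} Proc. Steklov Inst. Math. 240 (2003).
\item\label{Swanson} I. Swanson, \emph{Linear equivalence of ideal topologies.} Math. Z. 234 (2000).
\item\label{Tanaka} H. Tanaka, \emph{Minimal models and abundance for positive characteristic log surfaces.} Nagoya Math. J. 216 (2014).
\item\label{Tanaka-2} H. Tanaka, \emph{Semiample perturbations for log canonical varieties over an $F$-finite field containing an infinite perfect field.} Internat. J. Math. 28 (2017).
\item\label{Temkin} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces.} In: Nonarchimedean and tropical geometry, Springer, 2016.
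\item\label{W} J. Waldron, \emph{The LMMP for log canonical 3-folds in characteristic $p>5$.} Nagoya Math. J. 230 (2018).
\item\label{W4} J. Waldron, \emph{The cone theorem for effective fourfold pairs in characteristic $p>5$.} arXiv:2608.14236.
\item\label{Xu} Z. Xu, \emph{Note on the three-dimensional log canonical abundance in characteristic $>3$.} Nagoya Math. J. 255 (2024).
\end{enumerate}

\end{document}
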